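\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title[The multicomponent Fermi gas]{Ground state energy of the multicomponent Fermi gas with repulsive or attractive point interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the formulas of Gaudin, Yang, Sutherland and Takahashi for the ground state energy of the one-dimensional Fermi gas with point interaction. The number of components, their densities, and the sign and size of the coupling are arbitrary, and no string hypothesis is made. As an application, the attractive gas is shown to have a thermodynamic spin gap at every coupling.
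\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The Bethe ansatz expresses the ground state energy of certain quantum gases through linear integral equations. For bosons the method is well understood, and we recall the result in order to fix ideas. Given $g>0$ and $l\ge1$, put
\[
K_l(x)=\frac1{2\pi}\,\frac{lg}{x^2+(lg/2)^2},\qquad \varphi_l(x)=\int_0^xK_l=\frac1\pi\arctan\frac{2x}{lg}.
\]
Let $K_0$ be the unit mass at the origin, so that $K_l*K_{l'}=K_{l+l'}$. For $N$ particles on a circle of length $L$, the Hamiltonian
\begin{equation}\label{H}
H_c=-\sum_{l=1}^N\partial_l^2+2c\sum_{l<l'}\delta(x_l-x_{l'})
\end{equation}
is defined by its quadratic form. Throughout, $g=|c|$.

\begin{theorem}[E.H. Lieb and W. Liniger \cite{LL}; see also \cite{YY69,Dor}]
Let $c>0$, $L\to\infty$ and $N/L\to p>0$. The lowest eigenvalue of $H_c$ on symmetric functions, divided by $L$, tends to $\int x^2\rho(x)\,dx$. Here $\rho$ has integral $p$, vanishes outside an interval $(-B,B)$, and satisfies $\rho=\frac1{2\pi}+K_2*\rho$ on that interval.
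\end{theorem}

This paper proves the corresponding statement for fermions with $\kappa\ge2$ internal states. The expected answer was found by M. Gaudin \cite{Gau} and C.N. Yang \cite{Yang} in 1967 for $\kappa=2$. For general $\kappa$ it is due to B. Sutherland \cite{Suth} when $c>0$ and to M. Takahashi \cite{Tak} when $c<0$. These derivations assume that the nested Bethe equations have a solution of a prescribed shape, that this solution gives the ground state, and that its roots acquire limiting densities. For $c<0$ the roots are complex and are further assumed to form strings. Recently J. Agerskov, R. Reuvers and J.P. Solovej \cite{ARS} confirmed the first two terms of the low density expansion in the repulsive case. In \cite[Appendix B]{ARS} they point out that no proof of the validity of the ansatz for the ground state seems to be known, even for $\kappa=2$.

The closest rigorous work concerns lattice models. Yang and Yang \cite{YY66} identified the ground state of the XXZ chain by continuation in the coupling, and condensation of its roots was proved in \cite{Koz,DKKMT}. For the Hubbard model, Lieb and Wu \cite{LW} analysed the integral equations by means of positive kernels, leaving open their uniqueness for prescribed unequal densities. Goldbaum \cite{Gol} treated the finite Hubbard ring with Brouwer's theorem, and its thermodynamic limit at half filling. In these papers there is at most one auxiliary level and the roots are real.

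\subsection{The Fermi gas and its integral equations}
Let $\vec N=(N_1,\dots,N_\kappa)$ and $N=\sum N_a$. Split the variables into groups of sizes $N_1,\dots,N_\kappa$, and let $H_c$ act on the $L$-periodic functions which are antisymmetric within each group. Its lowest eigenvalue is denoted by $E_L(\vec N;c)$.

For a family $u=(u_0,\dots,u_{\kappa-1})$ of functions or measures on $\RR$ we set $u_\kappa=0$ and
\[
\cL_0u=K_1*u_1,\qquad \cL_ju=K_1*(u_{j-1}+u_{j+1})-K_2*u_j,\quad 1\le j<\kappa .
\]
Fix densities $p_1\ge\dots\ge p_\kappa>0$. Put $P_j=\sum_{a>j}p_a$ and $q_r=p_r-p_{r+1}$, where $p_{\kappa+1}=0$.

\begin{definition}
A solution of Sutherland's system is a family of even functions $\rho_0,\dots,\rho_{\kappa-1}\ge0$ with $\int\rho_j=P_j$ such that, for some $B_j\in(0,\infty]$, $\rho_j$ vanishes outside $(-B_j,B_j)$ and
\[
\rho_j=\frac{\delta_{j0}}{2\pi}+\cL_j\rho\qquad\text{on }(-B_j,B_j).
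\]
\end{definition}

\begin{definition}
Let $\cA_{rr'}=K_{|r-r'|}+K_{|r-r'|+2}+\dots+K_{r+r'-2}$. A solution of Takahashi's system is a family of even functions $\rho_1,\dots,\rho_\kappa\ge0$ with $\int\rho_r=q_r$ such that, for some $B_r\in[0,\infty)$, $\rho_r$ vanishes outside $(-B_r,B_r)$ and
\[
\sum_{r'=1}^\kappa\cA_{rr'}*\rho_{r'}\le\frac r{2\pi}\quad\text{on }\RR,\qquad\text{with equality on }(-B_r,B_r).
\]
\end{definition}

Physically, $\rho_r$ is the density of bound states of $r$ particles, and the inequality says that the density of holes is non-negative. When $\kappa=2$ and $p_1=p_2$ one gets Gaudin's equation $\rho_2+K_2*\rho_2=1/\pi$.

\subsection{Statement of the main results}

\begin{theorem}\label{main}
Each of the two systems has exactly one solution. Let $L\to\infty$ and $N_a/L\to p_a$, $a=1,\dots,\kappa$. Then $E_L(\vec N;c)/L$ tends to a limit $e(\vec p\,)$. For $c>0$,
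\begin{equation}\label{erep}
e(\vec p\,)=\int x^2\rho_0(x)\,dx,
\end{equation}
where $(\rho_j)$ solves Sutherland's system. For $c<0$,
\begin{equation}\label{eatt}
e(\vec p\,)=\sum_{r=1}^\kappa\int\Big(rx^2-\frac{r(r^2-1)}{12}\,c^2\Big)\rho_r(x)\,dx,
\end{equation}
where $(\rho_r)$ solves Takahashi's system.
\end{theorem}

In the repulsive case the ansatz is also justified for a finite number of particles.

\begin{theorem}\label{finite}
Let $c>0$, let $N_1\ge\dots\ge N_\kappa$ be odd, and put $M_j=\sum_{a>j}N_a$. The equations
\begin{align*}
\frac{Lx^0_\alpha}{2\pi}+\sum_\beta\varphi_1(x^0_\alpha-x^1_\beta)&=\alpha-\frac{M_0+1}2,\\
\sum_{i=j\pm1}\sum_\beta\varphi_1(x^j_\alpha-x^i_\beta)-\sum_\beta\varphi_2(x^j_\alpha-x^j_\beta)&=\alpha-\frac{M_j+1}2,\qquad 1\le j<\kappa,
\end{align*}
in the unknowns $x^j_\alpha$, $1\le\alpha\le M_j$, have exactly one real solution, and $E_L(\vec N;c)=\sum_\alpha(x^0_\alpha)^2$.
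\end{theorem}

The plan of the proof comes from the work of L.G. Gonz\'alez Ricardo and G. L\'opez Lagomasino \cite{GL} on multi-level Hermite--Pad\'e polynomials, which develops a method of A.I. Aptekarev \cite{Apt}. There, too, one meets a chain of polynomials in which each level interacts only with its neighbours. A solution of the finite problem is produced by a soft argument and recognised through an independent uniqueness theorem. The limit is unique because each level inherits at most half of the error of each neighbour, and error is lost at the end of the chain. In our setting the simplicity of the ground state takes the place of the perfectness of Nikishin systems, minimisation takes the place of Brouwer's theorem, and the halving estimate holds for the $L^1$ distance between distribution functions.

For $c<0$ one more idea is needed. We never solve the equations for the complex roots. We solve a large repulsive system with real roots, which describes the holes in the Fermi sea, and recover the particles from it by an identity between Wronskians. Particle--hole transformations of Bethe equations are well known as algebraic identities \cite{Woy,KSZ,HLM}. Here they are combined with bounds which do not depend on the number of holes.

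\subsection{Outline of the paper}
Subsection 2.1 collects convolution identities. Subsection 2.2 introduces the two real systems and estimates their solutions. Subsection 2.3 recalls two algebraic results from \cite{MV,MTV} and uses them to construct eigenfunctions. Solutions are continued in the coupling in Subsection 2.4, and the passage from holes to particles is made in Subsection 2.5. Section 3 contains the proofs of the theorems and the application to the spin gap.

\section{Auxiliary results}

In this section $N_1\ge\dots\ge N_\kappa$ are odd and $N_{\kappa+1}=0$.

\subsection{Convolution identities}
We convolve only bounded functions and measures whose mass on unit intervals is uniformly bounded. Let $s(x)=(2g\cosh(\pi x/g))^{-1}$ and $\cR=s*K_1$. Both are even, positive and decreasing on $(0,\infty)$, and both have integral $1/2$. With $t=e^{-g|\omega|/2}$, the Fourier transforms of $K_l$, $s$ and $\cR$ are $t^l$, $t/(1+t^2)$ and $t^2/(1+t^2)$. Hence, as in \cite{LW},
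\begin{equation}\label{half}
\cL_ju=s*(u_{j-1}+u_{j+1})+\cR*(\cL_ju-u_j),\qquad 1\le j<\kappa .
\end{equation}
For $j\ge1$ we also have $\cL_ju-u_j=K_1*(u_{j-1}-K_1*u_j)-(u_j-K_1*u_{j+1})$. Therefore the system $v_j=\delta_{j0}\theta+\cL_ju-u_j$, $0\le j<\kappa$, is equivalent to each of the systems
\begin{align}
u_j-K_1*u_{j+1}&=K_j*\theta-\sum_{i\le j}K_{j-i}*v_i,\label{tri1}\\
u_j&=\sum_{l=j}^{\kappa-1}K_{2l-j}*\theta-\sum_{i=0}^{\kappa-1}\cA_{\kappa-j,\kappa-i}*v_i.\label{tri2}
\end{align}

\begin{lemma}\label{pos}
Let $\mu_j$ be positive measures and $\sigma_j=\delta_{j0}/2\pi+\cL_j\mu$. If $\mu_j\le\max(\sigma_j,0)\,dx$ for all $j$, then $\sigma_j\ge0$ for all $j$.
\end{lemma}

\begin{proof}
This is clear for $j=0$. For $j\ge1$ let $\epsilon=\sup\max(-\sigma_j,0)<\infty$. Then $\sigma_j-\mu_j\ge-\epsilon$, and \eqref{half} gives $\sigma_j\ge-\epsilon/2$. Thus $\epsilon=0$.
\end{proof}

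\subsection{Two systems of real equations}
Given integers $\nu_1\ge\dots\ge\nu_\kappa>0$, put $M_j=\sum_{a>j}\nu_a$. For a configuration $x=(x^j_\alpha)$ of real numbers, $0\le j<\kappa$, $1\le\alpha\le M_j$, let
\[
R_j(u)=\prod_\alpha(u-x^j_\alpha),\quad R_\kappa=1,\qquad F_j(u)=\frac12\sum_\alpha\sgn(u-x^j_\alpha),\qquad Z_j=\delta_{j0}\Theta+\cL_jF .
\]
We study the equations
\begin{equation}\label{bethe}
Z_j(x^j_\alpha)=I^j_\alpha .
\end{equation}
To obtain $I^j_1<\dots<I^j_{M_j}$, take $M_j+m_j$ numbers with unit spacing centred at the origin and delete the $m_j$ central ones. Two choices of the data will be used.
\begin{itemize}
\item[(R)] $\nu_a=N_a$, $m_j=0$ and $\Theta(u)=Lu/2\pi$. This is the system of Theorem \ref{finite}. We put $w_a=N_a$.
\item[(H)] For an odd $n>N_1$, $\nu_a=n-N_{\kappa+1-a}$, $m_j=N_{\kappa-j}-N_{\kappa+1-j}$ and $\Theta(u)=\frac n\pi\arctan\frac ub$, where $b=2n/L$. All $M_j$ are even. We put $w_a=n$.
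\end{itemize}
In both cases $0<\Theta'\le L/2\pi$ and $u\Theta(u)\ge w_1|u|/2-C_\Theta$, with $C_\Theta=\pi N_1^2/8L$ and $C_\Theta=nb/\pi$ respectively.

The roots of one level of a solution are distinct, because $Z_j$ separates them. We call $x$ \emph{ordered} if $x^j_\alpha$ is non-decreasing in $\alpha$, and \emph{symmetric} if $x^j_\alpha=-x^j_{M_j+1-\alpha}$. Equations \eqref{bethe} say that $x$ is a critical point of the Yang--Yang function (cf.\ \cite{YY69})
\[
\cY_g(x)=\sum_\alpha\int_0^{x^0_\alpha}\Theta+\sum_{j\ge0}\sum_{\alpha,\beta}\int_0^{x^j_\alpha-x^{j+1}_\beta}\varphi_1-\sum_{j\ge1}\sum_{\alpha<\beta}\int_0^{x^j_\alpha-x^j_\beta}\varphi_2-\sum_{j,\alpha}I^j_\alpha x^j_\alpha .
\]
Let $t_j(\tau)$ be the number of $x^j_\alpha>\tau$ if $\tau>0$, and the number of $x^j_\alpha<\tau$ if $\tau<0$. Put $t_\kappa=0$ and $d_a=t_{a-1}-t_a$.

\begin{lemma}\label{real}
\emph{(i)} Every solution satisfies
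\begin{equation}\label{apriori}
\max_{j,\alpha}|x^j_\alpha|\le\int\sum_ad_a(\tau)^2\,d\tau\le2M_0C_\Theta+g\kappa^2M_0^2 .
\end{equation}
\emph{(ii)} The minimum of $\cY_g$ over symmetric configurations is attained at an ordered solution.

\noindent\emph{(iii)} In case \emph{(R)}, any solutions satisfy $\limsup_{g\to0}\sum_\alpha(x^0_\alpha)^2\le E_L(\vec N;0)$.

\noindent\emph{(iv)} In case \emph{(H)}, the minimisers in \emph{(ii)} converge as $g\to0$, and in the limit
\[
\frac{R_{a-1}(u)}{R_a(u)}=\prod_{N_{\kappa+1-a}/2<|l|<n/2}\Big(u-b\tan\frac{\pi l}n\Big),\qquad l\in\ZZ .
\]
\end{lemma}

\begin{proof}
As $g\to0$, $\cY_g$ tends locally uniformly to $\cY_0=\sum_\alpha\int_0^{x^0_\alpha}\Theta+\mathcal S$, where $\mathcal S$ consists of the last three sums with each $\int_0^y\varphi_l$ replaced by $|y|/2$. The distance between two points is the measure of the set of $\tau$ which separate them. The sum of any $t$ of the numbers $I^j_\alpha$ is at most $t(M_j+m_j-t)/2$ in modulus. Hence
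\begin{align}
2\mathcal S(x)&\ge\int\Big[\sum_{j\ge0}\big(t_j(M_{j+1}-t_{j+1})+t_{j+1}(M_j-t_j)-t_j(M_j+m_j-t_j)\big)-\sum_{j\ge1}t_j(M_j-t_j)\Big]d\tau\notag\\
&=\int\sum_a(d_a^2-w_ad_a)\,d\tau,\label{cake}
\end{align}
with equality for ordered symmetric $x$.

Now $\sum w_ad_a\le w_1t_0$, $\int t_0=\sum|x^0_\alpha|$, and $0\le|y|/2-y\varphi_l(y)\le lg/2\pi$. Consequently
\[
2\langle\nabla\cY_g(x),x\rangle\ge\int\sum_ad_a^2\,d\tau-2M_0C_\Theta-g\kappa^2M_0^2 .
\]
Since $\sum d_a^2\ge1$ whenever some $t_j\ne0$, this proves (i). It also shows that $\cY_g\to\infty$ at infinity. The function $\cY_g$ is invariant under the reflection which defines symmetry, so a symmetric minimiser is a critical point. Sorting each level preserves symmetry and does not increase $\cY_g$. This gives (ii).

Put $\theta_a=w_a/2-\Theta(|\tau|)$. By \eqref{cake}, $2\cY_0\ge\int\sum_a[(d_a-\theta_a)^2-\theta_a^2]\,d\tau$. Fix $\tau$ with $\theta_a\notin\ZZ+\frac12$. We minimise the integrand over integers, subject to $t_j\ge0$ in case (R), and to $t_j\le M_j/2$ in case (H). The latter constraint holds for symmetric $x$. Let $\theta_a'$ be the integer nearest to $\theta_a$. We claim that the only minimiser is
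\[
d_a^*=\max(\theta_a',0)\ \text{ in case (R)},\qquad d^*_a=\min(\theta_a',\nu_a/2)\ \text{ in case (H)}.
\]
Set $\gamma_0=0$, $\gamma_a=0$ if $d_a^*=\theta_a'$, and $\gamma_a=2(d_a^*-\theta_a)$ otherwise. Then $(d_a-\theta_a)^2\ge(d_a^*-\theta_a)^2+\gamma_a(d_a-d_a^*)$, strictly if $d_a\ne d_a^*$. Moreover
\[
\sum_a\gamma_a(d_a-d_a^*)=\sum_a(\gamma_a-\gamma_{a-1})(t_{a-1}-t^*_{a-1})\ge0 .
\]
Indeed, in case (R) the $\gamma_a$ are non-decreasing and change only where $t^*_{a-1}=0$. In case (H) they are non-increasing and change only where $t^*_{a-1}=M_{a-1}/2$. The claim follows.

In case (H) the $d_a^*$ belong to the ordered symmetric configuration described in (iv), which is therefore the only ordered symmetric minimiser of $\cY_0$. Together with (i) this proves (iv). In case (R) we obtain
\[
\cY_0\ge-\sum_a\sum_{0<l<N_a/2}\int\Big(l-\frac{L|\tau|}{2\pi}\Big)_+d\tau=-\frac L{4\pi}E_L(\vec N;0).
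\]
If $x$ is a limit point of solutions as $g\to0$, the identity $\langle\nabla\cY_g,x\rangle=0$ gives $\frac L{2\pi}\sum(x^0_\alpha)^2+\mathcal S(x)=0$. Thus $\cY_0(x)=-\frac L{4\pi}\sum(x^0_\alpha)^2$, and (iii) follows.
\end{proof}

The next estimate is uniform in $n$ and $g$.

\begin{lemma}\label{disc}
An ordered symmetric solution of \emph{(H)} satisfies $|Z_j-F_j|\le2(m_j+1)$ on $\RR$. Consequently, with $C$ depending only on $\kappa$,
\begin{equation}\label{discr}
\Big|F_j-\sum_{l=j}^{\kappa-1}K_{2l-j}*\Theta\Big|\le CN .
\end{equation}
\end{lemma}

\begin{proof}
The function $G=Z_j-F_j$ is odd. Its values and one-sided limits at the roots of level $j$, and its limits at $\pm\infty$, are at most $(m_j+1)/2$ in modulus. For $j=0$ this suffices, because $Z_0$ is increasing.

Let $j\ge1$ and suppose that $\Gamma=\sup|G|>(m_j+1)/2$. Then $G(y_0)=\Gamma$ at a point $y_0$ which is not a root. Let $y_1\le\infty$ be the next root to the right. On $[y_0,y_1)$ the function $F_j$ is constant and $s*(F_{j-1}+F_{j+1})$ is increasing, so \eqref{half} gives
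\begin{equation}\label{gap}
G(y)\ge\Gamma+\cR*G(y)-\cR*G(y_0),\qquad y_0\le y<y_1 .
\end{equation}
In particular $G\ge0$ there. If $y_1<\infty$, write
\[
\cR*G(y_0)-\cR*G(y_1)=\int\big(\cR(y-y_0)-\cR(y-y_1)\big)G(y)\,dy .
\]
The bracket is positive to the left of $(y_0+y_1)/2$ and negative to the right. The region to the left of this midpoint contributes at most $\Gamma/2$, the region between the midpoint and $y_1$ at most $0$, and the region $y>y_1$ at most $\Gamma/4$. If $y_1=\infty$, the difference is at most $\Gamma/2$, since $G(+\infty)\ge0$. Letting $y\to y_1$ in \eqref{gap} we get $\Gamma/4\le(m_j+1)/2$. Finally, \eqref{discr} follows from \eqref{tri2}.
\end{proof}

\subsection{Spaces of polynomials and eigenfunctions}
Write $f^{[l]}(u)=f(u+ilg/2)$, $f^\pm=f^{[\pm1]}$, and $\Wr(f_1,\dots,f_r)=\det(f_a^{[r+1-2l]})_{a,l=1}^r$. Let $\Omega_\nu$ be the affine space of all $\kappa$-dimensional spaces of polynomials with a basis of degrees $\nu_a+\kappa-a$, $a=1,\dots,\kappa$. For $X\in\Omega_\nu$ let $Q_X$ be the Wronskian of a basis, made monic. It has degree $M=M_0$. We denote its zeros by $k_1,\dots,k_M$, and call $X$ \emph{regular} if they are simple and no two differ by $ig$.

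Expanding the Wronskian of $f$ together with a basis, we see that $X$ is the set of polynomial solutions of
\begin{equation}\label{diffeq}
\sum_{l=0}^\kappa(-1)^lT_l\,f^{[\kappa-2l]}=0,\qquad T_0=Q_X^-,\quad T_\kappa=Q_X^+ .
\end{equation}
The $T_l$ are polynomials of degree $M$ whose leading coefficients do not depend on $X$. Let $\Pi_{\alpha\beta}$ transpose two tensor factors. On $(\CC^\kappa)^{\otimes M}$ consider the transfer matrix
\[
\mathsf t(u)=\operatorname{tr}_0\,(u-k_M+ig\Pi_{0M})\cdots(u-k_1+ig\Pi_{01}),
\]
where $0$ labels an auxiliary copy of $\CC^\kappa$. We use two known results, stated here after an affine change of the variable.

\medskip
\noindent\textbf{(A)} (Mukhin and Varchenko \cite{MV}.) \emph{Let $R_j$ be monic of degree $M_j$ with simple zeros, and let $R_j$ be coprime to $R_j^{[2]}$ and to $R_{j+1}^\pm$. The equations}
\begin{equation}\label{mult}
R_{j-1}^-R_{j+1}^-R_j^{[2]}+R_{j-1}^+R_{j+1}^+R_j^{[-2]}=0\quad\text{at the zeros of }R_j,\qquad1\le j<\kappa,
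\end{equation}
\emph{hold if and only if there are polynomials $h_a$ of degrees $\nu_a+\kappa-a$ such that each $R_j$ is proportional to $\Wr(h_{j+1},\dots,h_\kappa)$.}

\medskip
\noindent\textbf{(B)} (Mukhin, Tarasov and Varchenko \cite[Section 6]{MTV}.) \emph{The map $X\mapsto Q_X$ from $\Omega_\nu$ to the monic polynomials of degree $M$ is finite and onto. If no two $k_\alpha$ differ by $ig$, the algebra of functions on the scheme-theoretic fibre over $\prod(u-k_\alpha)$ acts, by its regular representation, on the highest weight vectors of weight $\nu$ in $(\CC^\kappa)^{\otimes M}$. The element $T_1^+(u)$ acts as $\mathsf t(u)$.}

\medskip
Both results remain true with $-g$ in place of $g$. For $c=\pm g$ and regular $X$ put
\[
S_{\alpha\beta}=\frac{k_\alpha-k_\beta+ic\,\Pi_{\alpha\beta}}{k_\alpha-k_\beta+ic},\qquad U_\alpha=S_{\alpha,\alpha-1}\cdots S_{\alpha1}S_{\alpha M}\cdots S_{\alpha,\alpha+1}.
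\]
When $c=g$ we have $U_\alpha=\mathsf t(k_\alpha)/Q_X(k_\alpha+ig)$. For real $k$ these operators are unitary.

\begin{lemma}\label{alg}
Let $X\in\Omega_\nu$ be regular and $c=g$.

\noindent\emph{(i)} The $U_\alpha$ have a common eigenvector $\xi\neq0$ of weight $\nu$ whose eigenvalues $u_\alpha$ satisfy $W^-(k_\alpha)=u_\alpha W^+(k_\alpha)$ for the Wronskian $W$ of any $\kappa-1$ elements of $X$. For $c=-g$ the same holds with $W^+$ and $W^-$ interchanged.

\noindent\emph{(ii)} The numbers $k_\alpha$ and $u_\alpha$ determine $X$.

\noindent\emph{(iii)} If the $k_\alpha$ are real, the map $X\mapsto Q_X$ is locally biholomorphic at $X$.
\end{lemma}

\begin{proof}
By (B) there is an eigenvector with $u_\alpha=T_1^+(k_\alpha)/T_\kappa^+(k_\alpha)$. Since $k_\alpha$ is a simple zero, the functionals $f\mapsto f^{[\kappa-1-2l]}(k_\alpha)$, $0\le l<\kappa$, satisfy exactly one linear relation on $X$, up to a factor. Equation \eqref{diffeq} provides such a relation at each of the points $k_\alpha\pm ig/2$. Hence
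\begin{equation}\label{fusion}
T_{l+1}^+(k_\alpha)\,T_0^-(k_\alpha)=T_1^+(k_\alpha)\,T_l^-(k_\alpha),\qquad T_0^-(k_\alpha)\ne0 .
\end{equation}
In particular $u_\alpha=T_0^-(k_\alpha)/T_{\kappa-1}^-(k_\alpha)$. Expanding the Wronskian of $f$ and of $\kappa-1$ elements of $X$ gives a third relation, in which $W^-$ and $W^+$ take the places of $T_0^-$ and $T_{\kappa-1}^-$. This proves (i).

As in \cite{MN}, \eqref{fusion} and Lagrange interpolation recover $T_1,T_2,\dots$ successively from the $k_\alpha$ and $u_\alpha$. This proves (ii).

For (iii), take a tangent vector at $X$ along which $Q_X$ is stationary. It is a derivation at $X$ of the algebra in (B). Since $U_\alpha$ is unitary, the element $T_1^+(k_\alpha)$ is a root of a polynomial with simple zeros, so the derivation kills it. By \eqref{fusion} it kills every $T_l$. The variation of a basis of $X$ then solves \eqref{diffeq} and lies in $X$. Thus the tangent vector is zero.
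\end{proof}

\begin{lemma}\label{eig}
Let $c_i\ne0$ tend to $c\in\RR$. Let $X_i\in\Omega_{\vec N}$ be regular for the coupling $c_i$, and suppose that $Q_{X_i}\to Q$. Let $\eta_i$ be holomorphic functions which tend to $e^{iLu}$ uniformly on an open disc containing the zeros of $Q$. Assume that $\eta_i(k_\alpha)u_\alpha=1$ for the numbers $k_\alpha,u_\alpha$ attached to $X_i$. Then the sum of the squares of the zeros of $Q$ is an eigenvalue of $H_c$, with an eigenfunction which determines $Q$.
\end{lemma}

\begin{proof}
We recall Yang's construction \cite{Yang}. States may be viewed as totally antisymmetric functions with values in the subspace of weight $\vec N$ of $(\CC^\kappa)^{\otimes N}$. A smooth solution of $-\Delta\Psi=E\Psi$ on $x_1\le\dots\le x_N\le x_1+L$ extends to an eigenfunction provided that
\begin{gather}
(1+\Pi_{l,l+1})\Psi=0,\quad(\partial_{l+1}-\partial_l-c)(1-\Pi_{l,l+1})\Psi=0\qquad\text{on }x_l=x_{l+1},\label{contact}\\
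\Psi(x_1,\dots,x_N)=(-1)^{N-1}\Pi_{12}\cdots\Pi_{N-1,N}\,(e^{L\partial_N}\Psi)(x_2,\dots,x_N,x_1).\label{period}
\end{gather}
For regular data put $\Psi=\sum_\sigma A_\sigma\exp(i\sum_lk_{\sigma(l)}x_l)$, summed over permutations, where $A_{\rm id}=\xi$ and
\[
A_{\sigma\circ(l,l+1)}=-\frac{(k_{\sigma(l)}-k_{\sigma(l+1)})\Pi_{l,l+1}+ic}{k_{\sigma(l)}-k_{\sigma(l+1)}+ic}\,A_\sigma .
\]
This is consistent by the Yang--Baxter equation, and \eqref{contact} holds. Condition \eqref{period}, with a polynomial $\pi(-i\partial_N)$ in place of $e^{L\partial_N}$, amounts to $\pi(k_\alpha)U_\alpha\xi=\xi$ for all $\alpha$.

Apply this to $X_i$, with $\pi_i$ the Lagrange interpolant of $\eta_i$ at the zeros of $Q_{X_i}$. The resulting $\Psi_i$ is not zero, and it satisfies $Q_{X_i}(-i\partial_l)\Psi_i=0$ on $\RR^N$ for each $l$. Normalise the vector of its derivatives at the origin, of order less than $N$ in each variable, to have length one. A subsequence then converges, locally uniformly with all derivatives, to an entire function $\Psi\ne0$.

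The $\pi_i$ tend to the Hermite interpolant $\pi$ of $e^{iLu}$ at the zeros of $Q$, and $\pi(-i\partial_N)\Psi=e^{L\partial_N}\Psi$. Hence \eqref{contact} and \eqref{period} hold. Finally, every symmetric polynomial in the operators $-i\partial_l$ acts on $\Psi$ by its value at the zeros of $Q$.
\end{proof}

We also need a standard property of $H_c$. The sign of $\prod_{l<l'}\sin(\pi(x_{l'}-x_l)/L)$, taken over a group of odd size, is periodic in each variable. Multiplication by these signs turns $H_c$ into a Dirichlet Laplacian with a $\delta$-potential on the connected space of unordered configurations in which particles of the same group do not meet. By the Perron--Frobenius argument its lowest eigenvalue is simple for every real $c$. The eigenvalues are continuous in $c$, so
\begin{equation}\label{PF}
\text{the gap above $E_L(\vec N;c)$ is bounded away from $0$ when $c$ ranges over a compact set.}
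\end{equation}

\subsection{Continuation in the coupling}
Since $e^{2\pi i\varphi_l(y)}=-(y-ilg/2)/(y+ilg/2)$, exponentiating \eqref{bethe} gives \eqref{mult} and
\begin{equation}\label{level0}
e^{2\pi i\Theta}R_1^-=R_1^+\qquad\text{at the zeros of }R_0 .
\end{equation}
This holds in both cases (R) and (H), by the parity assumptions. The zeros are real and simple, so (A) attaches to each solution a regular space $Y=\operatorname{span}(h_a)\in\Omega_\nu$ with $Q_Y=R_0$.

\begin{lemma}\label{branch}
The solutions of \eqref{bethe} form finitely many disjoint continuous branches $g\mapsto x(g)$, each defined on all of $(0,\infty)$. A branch which is ordered and symmetric at one point is so everywhere.
\end{lemma}

\begin{proof}
The map $Y\mapsto(R_j)$ is injective, because $R_{a-1}$ determines $h_a$ up to a factor and modulo $h_{a+1},\dots,h_\kappa$. It is proper by (B), and it commutes with complex conjugation. By Lemma \ref{alg}(iii), near a given solution the equations of levels $j\ge1$ therefore determine the roots of those levels as real analytic, real valued functions of $k=x^0$. By scaling, these functions are also analytic in $g$.

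There remain the equations $\Theta(k_\alpha)+\vartheta_\alpha(k)=I^0_\alpha$, where $\vartheta_\alpha=\sum_\beta\varphi_1(k_\alpha-x^1_\beta(k))$. By Lemma \ref{alg}(i), $(-1)^{M_1}e^{2\pi i\vartheta_\alpha}$ is an eigenvalue of the unitary operator $U_\alpha$. For $\beta\ne\alpha$ only one factor of $U_\alpha$ depends on $k_\beta$, and
\[
\frac1{2\pi i}\,S_{\alpha\beta}^{-1}\,\partial_{k_\beta}S_{\alpha\beta}=-K_2(k_\alpha-k_\beta)\,\frac{1-\Pi_{\alpha\beta}}2\le0 .
\]
First order perturbation theory gives $\partial\vartheta_\alpha/\partial k_\beta\le0$. Translation invariance gives $\sum_\beta\partial\vartheta_\alpha/\partial k_\beta=0$. As $\Theta'>0$, the Jacobian of the remaining equations is strictly diagonally dominant.

Thus the projection of the solution set to $g\in(0,\infty)$ is a local homeomorphism. It is proper by \eqref{apriori}, hence a finite covering. Order persists along a branch because roots of one level cannot meet. Symmetry persists because the reflection of a branch is a branch.
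\end{proof}

\subsection{From holes to particles}
In this subsection we consider case (H). For each $n$ fix a branch which contains minimisers from Lemma \ref{real}(ii) for a sequence of couplings tending to $0$. It is ordered and symmetric. Put $A(u)=(1+iu/b)^n$ and $\bar A(u)=(1-iu/b)^n$, so that $e^{2\pi i\Theta}=A/\bar A$.

\begin{lemma}\label{dual}
To each point of the branch there correspond a space $X\in\Omega_{\vec N}$ and real monic polynomials $Q_0=1,Q_1,\dots,Q_\kappa=Q_X$ of degree at most $N$ such that
\begin{equation}\label{QQ}
2(i/b)^nR_jQ_{j+1}=A^{[-j]}R_{j+1}^-Q_j^+-\bar A^{[j]}R_{j+1}^+Q_j^-,\qquad0\le j<\kappa .
\end{equation}
If $W$ is the Wronskian of $\kappa-1$ elements of $X$, then $Q_X$ divides $A^{[1-\kappa]}W^+-\bar A^{[\kappa-1]}W^-$. If the zeros of $Q_X$ lie in $|u|<b-\kappa g$, then $W$ can be chosen so that $W^+$ vanishes at none of them.
\end{lemma}

\begin{proof}
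Let $h=(h_1,\dots,h_\kappa)$, and define a vector $v$ by $y\cdot v=\det(y,h^{[\kappa-2]},h^{[\kappa-4]},\dots,h^{[2-\kappa]})$ for $y\in\CC^\kappa$. Up to sign, $v_a$ is the Wronskian of the $h_{a'}$ with $a'\ne a$. By Lemma \ref{alg}(i) and \eqref{level0},
\[
f=\frac{Av^--\bar Av^+}{\Wr(h_1,\dots,h_\kappa)}
\]
is a vector of polynomials. Since $n$ is odd, $\deg f_a=n-\nu_a+a-1=N_{\kappa+1-a}+a-1$. Hence $X=\operatorname{span}(f_a)$ lies in $\Omega_{\vec N}$. Let $Q_j$ be $\Wr(f_1,\dots,f_j)$, made monic. By construction,
\begin{equation}\label{bil}
h^{[\kappa-1]}\cdot f=A,\qquad h^{[\kappa-3]}\cdot f=\dots=h^{[3-\kappa]}\cdot f=0,\qquad h^{[1-\kappa]}\cdot f=(-1)^\kappa\bar A ,
\end{equation}
where the middle relations are absent for $\kappa=2$.

Consider the sum $\sum_a\Wr(h_a,h_{j+2},\dots,h_\kappa)\Wr(f_a,f_1,\dots,f_j)$. Only the term $a=j+1$ is non-zero, and it is proportional to $R_jQ_{j+1}$. On the other hand, we may expand the two determinants along $h_a$ and $f_a$. By \eqref{bil} only the two pairs of opposite extreme shifts survive, and they give a multiple of the right side of \eqref{QQ}. Comparing leading coefficients proves \eqref{QQ}. It follows by induction that the $Q_j$ are real.

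Relations \eqref{bil} are preserved by dual changes of the bases $h$ and $f$. The same computation with $j=\kappa-1$ therefore gives the divisibility statement.

Finally, let $|k|<b-\kappa g$ and suppose that $f^{[\kappa-1]}(k),\dots,f^{[3-\kappa]}(k)$ satisfy a non-trivial linear relation. Let $l$ be the largest shift which occurs in it. Multiplying by $h^{[l+1-\kappa]}(k)$ and using \eqref{bil}, we get $\bar A^{[l]}(k)=0$, which is false. These vectors are thus independent, so $W^+(k)\ne0$ for a generic choice of $W$.
\end{proof}

By \eqref{QQ} the $Q_j$ depend continuously on $g$. The zeros of $A-\bar A$ are $b\tan(\pi l/n)$, $|l|<n/2$. Hence Lemma \ref{real}(iv) shows that, along the chosen sequence $g\to0$,
\begin{equation}\label{start}
Q_{j+1}(u)/Q_j(u)\to\prod_{|l|<N_{\kappa-j}/2}\Big(u-b\tan\frac{\pi l}n\Big).
\end{equation}
Note that $b\tan(\pi l/n)\to2\pi l/L$ as $n\to\infty$. With $b_j=b+jg/2$, the quotient of the two terms on the right of \eqref{QQ} is
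\[
\Phi_j(u)=\Big(\frac{b_j+iu}{b_j-iu}\Big)^n\,\frac{R_{j+1}^-}{R_{j+1}^+}\,\frac{Q_j^+}{Q_j^-}.
\]

\begin{lemma}\label{bound}
Given $g_0,\lambda>0$, there is $\varrho=\varrho(\kappa,g_0,\lambda)$ with the following property. If $N\le\lambda L$ and $n$ is large enough, depending on $L$, then for all $g\in(0,g_0]$ the zeros of every $Q_j$ lie in $|u|<\varrho$, and
\begin{equation}\label{small}
|\Phi_j(u)|\le\exp(-L\im u/|u|^2),\qquad|u|\ge\varrho,\quad\im u\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $j$. Suppose that the zeros of $Q_j$ lie in $|u|\le\varrho_j$. Choose $\varrho'>\max(2\varrho_j+2g_0,\pi\lambda+1)$ with $\varrho'^2\ge8(2\pi\lambda g_0+1)$, and take $n$ so large that $\varrho'\le b_j\le2b$. Let $|u|\ge\varrho'$ and $y=\im u\ge0$.

The logarithm of the modulus of the first factor of $\Phi_j$ is at most
\[
-\frac{2nb_jy}{(b_j+|u|)^2}\le-\frac{L\varrho'^2y}{8|u|^2}.
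\]
The second factor has modulus at most $1$. The branch of $\log(Q_j^+/Q_j^-)$ which vanishes at infinity is holomorphic in $|u|\ge\varrho'$. It is bounded by $2N$, is imaginary on the real axis, and has derivative at most $4Ng/|u|^2$ in modulus. Integration along a circle shows that its real part is at most $2\pi Ngy/|u|^2$. This proves \eqref{small} for $|u|\ge\varrho'$. By \eqref{QQ}, the zeros of $Q_{j+1}$ in that region are real, and $\Phi_j=1$ at them.

For real $u\ge\varrho'$ we have $\Phi_j=e^{2\pi i\vartheta}$, where
\[
\vartheta(u,g)=\frac n\pi\arctan\frac u{b_j}+K_1*F_{j+1}(u)+\frac1{2\pi i}\log\frac{Q_j^+}{Q_j^-}(u)
\]
is continuous. By symmetry and \eqref{discr}, the middle term lies between $0$ and $\kappa Lu/2\pi+CN$.

Let $\zeta(g)$ be the maximum of $\varrho'$ and the real parts of the zeros of $Q_{j+1}$. It is continuous, and by \eqref{start} it equals $\varrho'$ for some arbitrarily small $g$. On a maximal interval where $\zeta>\varrho'$, the integer $\vartheta(\zeta(g),g)$ is constant. It equals $\vartheta(\varrho',g_1)$, where $g_1>0$ is the left endpoint. Therefore
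\[
\frac n\pi\arctan\frac{\zeta(g)}{2b}\le C'(L\varrho'+N),\qquad C'=C'(\kappa).
\]
Since $b=2n/L$, this gives $\zeta(g)\le5\pi C'(\varrho'+\lambda)$ for large $n$. Negative zeros are bounded in the same way, and the induction is complete.
\end{proof}

\begin{lemma}\label{ident}
Let $E_n(g)$ be the sum of the squares of the zeros of $Q_\kappa$. Then $E_n(g)\to E_L(\vec N;-g)$ as $n\to\infty$, for every $g>0$.
\end{lemma}

\begin{proof}
Fix $g_0$. For large $n$ and $g\le g_0$ choose $W$ as in Lemma \ref{dual}, and put $\eta=A^{[1-\kappa]}/\bar A^{[\kappa-1]}$. Then $W^-/W^+-\eta$ is holomorphic near the zeros of $Q_X$ and vanishes at them, counting multiplicities.

Regular spaces are dense in $\Omega_{\vec N}$ by (B). Take a regular $\tilde X$ close to $X$, with $\tilde W$ close to $W$. Let $\tilde\eta$ be $\eta$ plus the Lagrange interpolant of $\tilde W^-/\tilde W^+-\eta$ at the zeros of $Q_{\tilde X}$. By Hermite's integral formula this interpolant tends to $0$ as $\tilde X\to X$. By Lemma \ref{alg}(i) with $c=-g$, we have $\tilde\eta(k_\alpha)u_\alpha=1$ for $\tilde X$.

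As $n\to\infty$, $\eta\to e^{iLu}$ uniformly for bounded $u$ and $g\le g_0$. By Lemmas \ref{bound} and \ref{eig}, if $n_i\to\infty$ and $g_i\to g\in[0,g_0]$, the sequence $E_{n_i}(g_i)$ is bounded and its limit points are eigenvalues of $H_{-g}$. Hence the distance from $E_n(g)$ to the spectrum of $H_{-g}$ tends to $0$ uniformly on $(0,g_0]$.

The function $E_n$ is real and continuous. By \eqref{start}, when $n$ is large it is close to the lowest eigenvalue for some small $g$. By \eqref{PF} it stays close to the lowest eigenvalue on all of $(0,g_0]$.
\end{proof}

\section{Proof of main results}

\subsection{Uniqueness for the integral equations}\label{uniq}
We first give the two systems a common form. For a solution of Sutherland's system put $\mu_j=\rho_j$. For a solution of Takahashi's system put
\[
\mu_{\kappa-r}=\frac r{2\pi}-\sum_{r'}\cA_{rr'}*\rho_{r'}\ge0 .
\]
Let $\sigma_j=\delta_{j0}/2\pi+\cL_j\mu$. In the first case $\sigma_j\ge0$ by Lemma \ref{pos}. In the second case $\sigma_j=\mu_j+\rho_{\kappa-j}$ by \eqref{tri2}. Let $\mathsf F_j$ and $z_j$ be the odd primitives of $\mu_j$ and $\sigma_j$. Then
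\begin{equation}\label{fixed}
\mathsf F_j=\chi_j(z_j),\qquad\chi_j(y)=\begin{cases}\sgn y\,\min(|y|,P_j/2)&\text{for Sutherland's system},\\ \sgn y\,(|y|-q_{\kappa-j}/2)_+&\text{for Takahashi's system}.\end{cases}
\end{equation}

Take two solutions of the same system and denote differences by $\delta$. We check that $\delta\mathsf F_j\in L^1$. For Takahashi's system this is clear, since the odd primitive of $\delta\rho_r$ has compact support. For Sutherland's system it suffices to show that the $\mu_j$ have finite first moments. If $j=0$ or $p_j>p_{j+1}$, then $z_j(\infty)>P_j/2$ and $\mu_j$ has compact support. Otherwise $z_j(\infty)=P_j/2$, so $\mu_j=\sigma_j=s*(\mu_{j-1}+\mu_{j+1})$ by \eqref{half}. Thus the numbers $y_j=\int\min(|x|,T)\,d\mu_j$ satisfy $y_0\le C$, $y_\kappa=0$ and $y_j\le\frac12(y_{j-1}+y_{j+1})+C$, with $C$ independent of $T$. Hence $y_j\le C+Cj(\kappa-j)$, as required.

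Put $a_j=\|\delta\mathsf F_j\|_1$ and $a_j'=\|\delta z_j-\delta\mathsf F_j\|_1$. Both $\chi_j(y)$ and $y-\chi_j(y)$ are non-decreasing, so $\|\delta z_j\|_1=a_j+a_j'$. Since $\delta z_j=\cL_j\delta\mathsf F$, identity \eqref{half} gives
\[
a_0\le a_1,\qquad a_j+a_j'\le\tfrac12(a_{j-1}+a_{j+1})+\tfrac12a_j',\quad1\le j<\kappa .
\]
The sequence $(a_j)$ is therefore convex and non-decreasing. As $a_\kappa=0$, it vanishes. So the $\mu_j$ and $\sigma_j$ of the two solutions agree, and hence so do the solutions. \qed

\subsection{Proof of Theorem \ref{finite}}
A solution exists by Lemma \ref{real}(ii). Consider any branch of solutions of (R). By \eqref{level0} and Lemmas \ref{alg}(i) and \ref{eig}, $\sum(x^0_\alpha)^2$ is an eigenvalue of $H_g$, and it is continuous in $g$. By Lemma \ref{real}(iii) and \eqref{PF} it is the lowest eigenvalue for small $g$, and then for all $g$.

Two solutions with the same $g$ thus give the same eigenfunction, up to a factor. Hence they have the same zeros $k_\alpha$ of $R_0$ and the same $u_\alpha=e^{-ik_\alpha L}$. By Lemma \ref{alg}(ii) they have the same polynomials $R_j$. The labelling of the roots is then fixed by \eqref{bethe}. \qed

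\subsection{Proof of Theorem \ref{main}}
Assume first that $N_1\ge\dots\ge N_\kappa$ are odd. For $c>0$ take the solution of (R), which is ordered and symmetric by Lemma \ref{real}(ii). For $c<0$ take the solution of (H) chosen in Subsection 2.5, with $n=n(L)\ge L^2$ so large that Lemma \ref{bound} applies and $|E_n(g)-E_L(\vec N;c)|\le1$. Let $\mu_j^L=L^{-1}\sum_\alpha\delta_{x^j_\alpha}$. In view of Subsection \ref{uniq}, it is enough to find in every sequence of values of $L$ a subsequence along which \eqref{erep} or \eqref{eatt} holds with some solution of the corresponding system.

\smallskip
\emph{Limit densities.} The masses of $\mu_j^L$ on unit intervals are uniformly bounded; in case (H) this follows from \eqref{discr}. Pass to a subsequence with vague limits $\mu_j$, and define $\sigma_j$, $\mathsf F_j$, $z_j$ from them as in Subsection \ref{uniq}. Then $Z_j'/L\to\sigma_j$ and $Z_j/L\to z_j$ locally uniformly.

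In case (R), \eqref{apriori} gives $|\tau|\,t_j(\tau)^2\le CL^2$. So no mass escapes, and $\mu_j$ has mass $P_j$. In case (H), \eqref{discr} shows that $\mathsf F_j(x)-(\kappa-j)x/2\pi$ is bounded.

The roots are ordered and consecutive $I^j_\alpha$ differ by at least one. Therefore $L\mu_j^L(J)\le1+\int_J\max(Z_j',0)$ for every interval $J$. Thus $\mu_j\le\max(\sigma_j,0)\,dx$, and $z_j$ is non-decreasing by Lemma \ref{pos}.

At the roots, \eqref{bethe} reads $F_j/L=\chi_j(Z_j/L)+o(1)$. Hence \eqref{fixed} holds on the support of $\mu_j$. It extends by monotonicity to the bounded gaps of the support. Unbounded gaps occur only in case (R), and at their finite endpoint both sides of \eqref{fixed} have already reached $\pm P_j/2$. So \eqref{fixed} holds on $\RR$.

Differentiating it, we see in case (R) that $\rho_j=\mu_j$ solves Sutherland's system, with $(-B_j,B_j)=\{|z_j|<P_j/2\}$. In case (H), the function $\rho_r=\sigma_{\kappa-r}-\mu_{\kappa-r}$ equals $\sigma_{\kappa-r}$ on the bounded interval $\{|z_{\kappa-r}|<q_r/2\}$ and vanishes elsewhere. It has integral $q_r$, and $(\rho_r)$ solves Takahashi's system by \eqref{tri2}.

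\smallskip
\emph{The energy.} In case (R) we have $|x^0_\alpha|\le2\pi N/L$, and \eqref{erep} follows from Theorem \ref{finite}.

In case (H), Lemma \ref{bound} allows us to assume that $Q_j'/(LQ_j)\to C_j$ in $|u|>\varrho$. Put $\hat\rho_r(u)=\int\rho_r(x)(u-x)^{-1}dx$. Let $u=x+iy$ range over a disc in $y>\varrho+g$. There $\Phi_j$ is exponentially small by \eqref{small}, and the logarithmic derivative of $\bar A^{[j]}$, divided by $L$, tends to $-i/2$. Take the logarithmic derivative of \eqref{QQ}, divide by $L$, and pass to imaginary parts. With $\mathcal P_y$ the Poisson kernel, \eqref{tri1} gives
\[
\im(C_{j+1}-C_j^-)(u)=\pi\,\mathcal P_y*\Big(\mu_j-K_1*\mu_{j+1}-\frac1{2\pi}\Big)(x)=\im\sum_{l\le j}\hat\rho_{\kappa-l}^{\,[j-l]}(u).
\]
The two functions whose imaginary parts appear here are holomorphic near infinity and vanish there, so they coincide. Since $C_0=0$, iteration yields
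\[
C_\kappa=\sum_{r=1}^\kappa\big(\hat\rho_r^{\,[r-1]}+\hat\rho_r^{\,[r-3]}+\dots+\hat\rho_r^{\,[1-r]}\big).
\]
The coefficient of $u^{-3}$ on the left is $\lim E_n(g)/L$. On the right it is the expression in \eqref{eatt}.

\smallskip
\emph{Arbitrary parity.} We have $E_L(\vec N;c)\ge-CL$ for all $\vec N$. To see this, impose Neumann conditions on intervals of a small fixed length $\ell$. With $q$ particles in one interval, the kinetic energy is at least $(q-\kappa)_+^3/C\ell^2$ by antisymmetry. The interaction is at most half the kinetic energy plus $C(q^3+q^2/\ell)$ in modulus. For small $\ell$ the total is bounded below uniformly in $q$.

Tracing out one particle of group $a$ from the ground state changes the energy by $-(T_a+V_a)/N_a$. Here $T_a\ge0$ is the kinetic energy of that group and $V_a$ is its interaction energy with the others. If $c>0$ then $V_a\ge0$. If $c<0$ then $-V_a\le E_L(\vec N;c)-E_L(\vec N;2c)\le CL$. So removing a particle raises the ground state energy by at most $O(1)$. Relabel the groups in decreasing order of size and round the $N_a$ down and up to odd numbers. Up to $O(1)$, this places $E_L(\vec N;c)$ between two energies already treated. \qed

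\subsection{The spin gap of the attractive gas}
It has long been predicted that any attraction, however weak, makes the balanced gas resist polarisation \cite{KO,MR}. We prove this for the energy density.

\begin{corollary}
For every $c<0$ and $\bar p>0$ there is $\Delta>0$ such that
\[
e(\vec p\,)\ge e(\bar p,\dots,\bar p)+\Delta\,(p_1-p_\kappa)
\]
whenever $p_1\ge\dots\ge p_\kappa>0$ have mean $\bar p$.
\end{corollary}

\begin{proof}
Let $s_r$ have Fourier transform $\sinh(rg\omega/2)/\sinh(\kappa g\omega/2)$. Thus $s_\kappa=K_0$ and
\[
s_r(x)=\frac1{\kappa g}\,\frac{\sin(\pi r/\kappa)}{\cosh(2\pi x/\kappa g)+\cos(\pi r/\kappa)},\qquad r<\kappa .
\]
This kernel has mass $r/\kappa$ and second moment $r(\kappa^2-r^2)g^2/12\kappa$, and $\cA_{\kappa r}=\cA_{\kappa\kappa}*s_r$. Put $\rho=\sum_rs_r*\rho_r$. Then $\int\rho=\bar p$, and by \eqref{eatt}
\[
e(\vec p\,)=\kappa\int x^2\rho\,dx-\frac{\kappa(\kappa^2-1)}{12}c^2\bar p,\qquad\mu_0=\frac\kappa{2\pi}-\cA_{\kappa\kappa}*\rho\ge0 .
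\]
The convolution inverse of $\cA_{\kappa\kappa}$ is $K_0-\mathcal K$, where $\mathcal K=K_1*s_{\kappa-1}$ is even, decreasing on $(0,\infty)$ and of mass $1-1/\kappa$. Hence the odd primitives $\mathsf F$ and $\mathsf G$ of $\mu_0$ and $\rho$ satisfy
\[
z:=\mathsf F+\mathsf G=\frac x{2\pi}+\mathcal K*\mathsf F,
\]
the convolution being a principal value at infinity. On $(0,\infty)$ we have $\mathsf F\ge(z-\bar p/2)_+$. In the balanced case equality holds, and $\mathsf G=\bar p/2$ beyond a point $B$ which depends only on $\kappa$, $c$ and $\bar p$.

Let $\delta$ denote the difference from the balanced case. On odd functions, convolution with $\mathcal K$ has the non-negative kernel $\mathcal K(x-y)-\mathcal K(x+y)$, $x,y>0$. So the supremum on $(0,\infty)$ of the negative part of the bounded function $\delta\mathsf F$ is at most $1-1/\kappa$ times itself. Thus $\delta\mathsf F\ge0$ and $\delta z\ge0$ on $(0,\infty)$. For $x>B$ it follows that
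\[
\delta\mathsf F(x)\ge-\delta\mathsf G(x)=\int_x^\infty\rho\ge\sum_{r<\kappa}\frac{q_r}2\int_x^\infty s_r .
\]
Now $\delta\mathsf F=-\cA_{\kappa\kappa}*\delta\mathsf G$, the function $\delta\mathsf G$ is odd and decays exponentially, and $\int_0^\infty x\,(K_l(x-y)-K_l(x+y))\,dx=y$. Therefore
\[
\delta e=-4\kappa\int_0^\infty x\,\delta\mathsf G\,dx=4\int_0^\infty x\,\delta\mathsf F\,dx .
\]
Since $\sum_{r<\kappa}q_r=p_1-p_\kappa$, we may take $\Delta=2\min_{r<\kappa}\int_B^\infty x\int_x^\infty s_r(y)\,dy\,dx$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARS} J. Agerskov, R. Reuvers, and J.P. Solovej. Ground state energy of dilute Fermi gases in 1D. arXiv:2509.00536.

\bibitem{Apt} A.I. Aptekarev. Strong asymptotics of multiply orthogonal polynomials for Nikishin systems. Sb. Math. \textbf{190} (1999), 631--669.

\bibitem{Dor} T.C. Dorlas. Orthogonality and completeness of the Bethe ansatz eigenstates of the nonlinear Schroedinger model. Comm. Math. Phys. \textbf{154} (1993), 347--376.

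\bibitem{DKKMT} H. Duminil-Copin, K.K. Kozlowski, D. Krachun, I. Manolescu, and T. Tikhonovskaia. On the six-vertex model's free energy. Comm. Math. Phys. \textbf{395} (2022), 1383--1430.

\bibitem{Gau} M. Gaudin. Un syst\`eme \`a une dimension de fermions en interaction. Phys. Lett. A \textbf{24} (1967), 55--56.

\bibitem{Gol} P.S. Goldbaum. Existence of solutions to the Bethe ansatz equations for the 1D Hubbard model: finite lattice and thermodynamic limit. Comm. Math. Phys. \textbf{258} (2005), 317--337.

\bibitem{GL} L.G. Gonz\'alez Ricardo and G. L\'opez Lagomasino. Strong asymptotics of multi-level Hermite--Pad\'e polynomials. J. Math. Anal. Appl. \textbf{531} (2024), 127801.

\bibitem{HLM} C. Huang, K. Lu, and E. Mukhin. Solutions of $\mathfrak{gl}_{m|n}$ XXX Bethe ansatz equation and rational difference operators. arXiv:1811.11225.

\bibitem{KSZ} V. Kazakov, A. Sorin, and A. Zabrodin. Supersymmetric Bethe ansatz and Baxter equations from discrete Hirota dynamics. Nucl. Phys. B \textbf{790} (2008), 345--413.

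\bibitem{Koz} K.K. Kozlowski. On condensation properties of Bethe roots associated with the XXZ chain. Comm. Math. Phys. \textbf{357} (2018), 1009--1069.

\bibitem{KO} V.Ya. Krivnov and A.A. Ovchinnikov. One-dimensional Fermi gas with attraction between the electrons. Sov. Phys. JETP \textbf{40} (1975), 781--786.

\bibitem{LL} E.H. Lieb and W. Liniger. Exact analysis of an interacting Bose gas. I. Phys. Rev. \textbf{130} (1963), 1605--1616.

\bibitem{LW} E.H. Lieb and F.Y. Wu. The one-dimensional Hubbard model: a reminiscence. Physica A \textbf{321} (2003), 1--27.

\bibitem{MN} J.M. Maillet and G. Niccoli. Complete spectrum of quantum integrable lattice models associated to $Y(gl(n))$ by separation of variables. SciPost Phys. \textbf{6} (2019), 071.

\bibitem{MR} M. Mari\~no and T. Reis. Three roads to the energy gap. arXiv:2010.16174.

\bibitem{MTV} E. Mukhin, V. Tarasov, and A. Varchenko. Spaces of quasi-exponentials and representations of the Yangian $Y(\mathfrak{gl}_N)$. Transform. Groups \textbf{19} (2014), 861--885.

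\bibitem{MV} E. Mukhin and A. Varchenko. Solutions to the XXX type Bethe ansatz equations and flag varieties. Cent. Eur. J. Math. \textbf{1} (2003), 238--271.

\bibitem{Suth} B. Sutherland. Further results for the many-body problem in one dimension. Phys. Rev. Lett. \textbf{20} (1968), 98--100.

\bibitem{Tak} M. Takahashi. Many-body problem of attractive fermions with arbitrary spin in one dimension. Prog. Theor. Phys. \textbf{44} (1970), 899--904.

\bibitem{Woy} F. Woynarovich. Low-energy excited states in a Hubbard chain with on-site attraction. J. Phys. C \textbf{16} (1983), 6593--6604.

\bibitem{Yang} C.N. Yang. Some exact results for the many-body problem in one dimension with repulsive delta-function interaction. Phys. Rev. Lett. \textbf{19} (1967), 1312--1315.

\bibitem{YY66} C.N. Yang and C.P. Yang. One-dimensional chain of anisotropic spin-spin interactions. I. Phys. Rev. \textbf{150} (1966), 321--327.

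\bibitem{YY69} C.N. Yang and C.P. Yang. Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction. J. Math. Phys. \textbf{10} (1969), 1115--1122.

\end{thebibliography}
\end{document}
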